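\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\ep{\varepsilon}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\U{\mathcal{U}}
\def\C{\mathcal{C}}
\def\e{\mathfrak{e}}
\def\vt{\vartheta}

\title{\Large\bf Elliptic periodic solutions in two degrees of freedom: from linear stability to almost sure instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an elliptic periodic solution of a real-analytic, time-periodic Hamiltonian system with two degrees of freedom. If its frequencies are badly approximable and its twist is definite, it is Lyapunov unstable for almost every choice of the terms of order five and higher. The proof combines a drift theorem that needs no estimate on the splitting of separatrices with a network of resonances whose crossings are all nearly integrable.
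\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 37J25, 37J40, 70H14.}

\section{Introduction}

Boscaggin and Ortega \cite{BO} studied the planar problem
\begin{equation}\label{kep}
\ddot x=-\frac{x}{|x|^3}+\ep\,\nabla_xU(t,x),
\end{equation}
with $U$ of period $2\pi$ in $t$. They found conditions under which a periodic solution $x_\ep$ bifurcating from a Keplerian orbit is elliptic, and they left its Lyapunov stability open. This is an instance of a classical question. In periodic systems with two degrees of freedom the KAM tori do not confine the motion, and Arnold conjectured that an elliptic solution of a typical analytic system is unstable (see \cite{Fa,FPSS}).

Near an elliptic solution we use Floquet coordinates $\zeta\in\mathbb{C}^2$, so that
$$
H(t,\zeta)=\omega\cdot I+O(|\zeta|^3),\qquad I_j=|\zeta_j|^2,\quad t\in\T=\R/2\pi\Z .
$$
The frequency $\omega$ is \emph{badly approximable} if $|k\cdot\omega+l|\ge c|k|^{-2}$ for some $c>0$ and all $k\in\Z^2\setminus\{0\}$, $l\in\Z$. The Birkhoff normal form then begins with $\omega\cdot I+\frac12QI\cdot I$, and $Q$ is the \emph{twist}. Given any $w\in\,]0,1[$, consider the analytic function
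$$
V=\sum_{|\alpha|+|\beta|\ge5}\ \sum_{l\in\Z}a_{\alpha\beta l}\,w^{|\alpha|+|\beta|+|l|}\,\zeta^\alpha\bar\zeta^\beta e^{ilt}.
$$
The coefficients are independent, apart from the relations that make $V$ real. They are uniformly distributed in the unit disc, or in $[-1,1]$ when they must be real. We will prove the following

\begin{theorem}\label{main}
Assume that $H$ is real analytic, $\omega$ is badly approximable and $Q$ is definite. Then, for almost every $V$, the origin is Lyapunov unstable for $H+V$.
\end{theorem}

For small $w$ the function $V$ is as small as we wish on any given bounded complex domain. Thus instability is prevalent among the analytic systems with a prescribed jet of order four of this type. These are the systems with the best stability properties: the small divisors are as large as possible, the normal form is convex, and KAM tori have density one at the origin.

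\begin{corollary}\label{cor}
Let $U$ be analytic and let $x_\ep$ be an elliptic branch given by \cite[Theorem 1.1]{BO}. In every interval of small positive $\ep$ there is a set of Hausdorff dimension one with the following property. If $\ep$ belongs to it and the twist of $x_\ep$ is definite, then $x_\ep$ is Lyapunov unstable after almost every perturbation $V$ of the Hamiltonian of \eqref{kep}.
\end{corollary}

The theorem does not settle the whole conjecture. Badly approximable vectors have full Hausdorff dimension but measure zero, and indefinite twist is not treated. In the corollary $V$ depends on velocities as well as positions, and we do not compute the twist of $x_\ep$.

Unstable elliptic points of class $C^\infty$ were constructed by Douady and Le Calvez \cite{DL,Do}. Kaloshin, Mather and Valdinoci \cite{KMV} obtained generic instability for smooth, convex and \emph{resonant} points, assuming a theorem announced by Mather. The first analytic non-resonant examples are due to Fayad \cite{Fa}. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} approximated locally integrable analytic systems with at least five degrees of freedom by unstable ones. These analytic results construct special systems. We know of no published result on the instability of almost every analytic system.

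Generic Arnold diffusion near a convex integrable system is known in the smooth category, see \cite{BKZ,KZ}. In the analytic category it has been proved when a transverse homoclinic cylinder is given \cite{GT}, or is created by a first order perturbation \cite{CL,DZ}. Here the splitting is exponentially small and we know nothing about it. We borrow several ideas. Invariant curves as the only barriers to drift go back to Moeckel \cite{Mo} and Le Calvez \cite{LC}, and the use of recurrence appears in \cite{GLS}. The two-parameter estimate in Lemma \ref{gen} is modelled on Gelfreich and Turaev \cite{GT}. Lower bounds on the Fourier coefficients of a typical analytic function play a similar role in \cite{BC}.

The remaining sections are organized as follows. Section \ref{s2} contains two facts on twist Hamiltonians, used in Section \ref{s3} to prove drift along one resonance. Section \ref{s4} builds paths of resonances that cross only in a favourable way. Section \ref{s5} gives the normal forms and Section \ref{s6} analyses the crossings. Theorem \ref{main} and its corollary are proved in Section \ref{s7}. Replacing $H$ by $-H(t,\bar\zeta)$ if necessary, we assume $Q>0$, and we write $Q(b,k)=Qb\cdot k$ and $Q(b)=Q(b,b)$.

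\section{A property of pairs of twist Hamiltonians}\label{s2}

Let $\T^2$ be the torus of the variables $\varphi\in\R/\ell\Z$ and $t\in\T$. A \emph{twist Hamiltonian} is a $C^3$ function $e(\varphi,Y,t)$ with $\partial_Y^2e>0$. If the graph of a Lipschitz function $Y=\gamma(\varphi,t)$ is invariant, then $\gamma\,d\varphi-e\,dt$ is closed on it. Hence there are constants $c,\alpha$ and a function $S\in C^{1,1}(\T^2)$ with
\begin{equation}\label{hj}
\gamma=c+\partial_\varphi S,\qquad \partial_tS+e(\varphi,\gamma,t)=\alpha .
\end{equation}
We regard the flow on the graph as a flow on $\T^2$.

Consider two twist Hamiltonians $e^u,e^s$ and invariant graphs $\gamma^u,\gamma^s$ with the same constants $c,\alpha$. Put $E=e^u-e^s$ and $S=S^u-S^s$, and let $M$ be the set where $S$ is maximal. We assume
\begin{itemize}
\item[(N)] $E$ does not vanish identically on any arc of an orbit of $e^u$ or of $e^s$.
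\end{itemize}
A \emph{crossing point} is a point near which $E$ takes both signs on the $e^u$-orbit through it. A point $y\in M$ is a \emph{$u$-gate} if, for every neighborhood $B$ of $y$, there is $n$ such that every orbit segment of length $n$ on $\gamma^u$ meets $M\cap B$. We define $s$-gates in the same way.

\begin{proposition}\label{alt}
Assume that the flows on $\gamma^u$ and $\gamma^s$ have no closed orbits. Then one of the following holds.
\begin{itemize}
\item[(i)] The closure $Z$ of the set of crossing points on $\gamma^u$ has a connected subset, contained in a disc, with points strictly above and strictly below $\gamma^s$.
\item[(ii)] There are infinitely many $u$-gates and infinitely many $s$-gates.
\end{itemize}
\end{proposition}

\begin{proof}
By (N), an arc of orbit on which $E$ takes both signs contains a crossing point. In a flow box of $\gamma^u$ disjoint from $Z$ each arc therefore has a definite sign, and by continuity this sign is the same for all arcs. So there is a locally constant $\sigma=\pm1$ on $\T^2\setminus Z$ with $\sigma E\ge0$. On $Z$ we have $E=0$.

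Put $G=\gamma^u-\gamma^s$. By \eqref{hj}, $\nabla S=(G,-E-bG)$ with $b$ continuous, where $E$ is evaluated on $\gamma^u$. In particular $S$ is not constant. Sard's theorem holds for $C^{1,1}$ functions of two variables \cite{Ba}, so regular values are dense.

Suppose that a regular level circle bounds a disc $\mathbb D$. Then $(G,E)$ has winding number $\pm1$ on $\partial\mathbb D$. If (i) fails, $Z\cap\mathbb D$ splits into disjoint compact sets $Z_\pm$ with $\pm G>0$ on $Z_\pm\cap\partial\mathbb D$. Let $\tilde G$ be continuous and equal to $\pm1$ on $Z_\pm$, and let $\tilde E=\sigma\min(1,\mathrm{dist}(\cdot,Z))$. The field $(\tilde G,\tilde E)$ has no zero in $\mathbb D$. On $\partial\mathbb D$ its linear homotopy to $(G,E)$ has no zero either, a contradiction.

Suppose now that no regular level circle bounds a disc. Lift to the plane and take a component $C$ of $M$. It is unbounded, for otherwise a nearby regular level would contain a closed curve surrounding it. It lies in a strip of rational direction, bounded by two lifts of a regular level circle.

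For either flow, let $\pi(y)$ be the position at time zero of the orbit through $y$. The rotation number is irrational, so $\pi$ is proper on the strip and $\pi(C)$ contains a half-line. Choose $\xi$ inside this half-line and in the minimal set of the period map. For each $j$ large there is a continuum $C_j\subset C$ with $\pi(C_j)=[\xi-1/j,\xi+1/j]$, since otherwise $C$ would be disconnected. A subsequence converges to a connected subset of one orbit. On this subset $\nabla S=0$ and hence $E=0$, so by (N) it is a point $y$. Every orbit of the period map enters $]\xi-1/j,\xi+1/j[$ within a bounded time, and then it meets $C_j$. Thus $y$ is a gate. There are uncountably many choices of $\xi$, and (ii) follows.
\end{proof}

The next lemma compares invariant graphs $\gamma,\hat\gamma$ of two twist Hamiltonians $e,\hat e$. Let $v=S-\hat S$ be the difference of the functions in \eqref{hj}.

\begin{lemma}\label{comp}
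Let $\psi,\hat\psi$ be continuous on $\T^2$, and $C^1$ along the orbits on $\gamma$ and $\hat\gamma$ respectively. Assume that
$$
\big|\dot\psi+(e-\hat e)|_{\hat\gamma}\big|\le\delta,\qquad
\big|\dot{\hat\psi}+(e-\hat e)|_{\gamma}\big|\le\delta,\qquad
|c-\hat c|\max(|\partial_Ye|,|\partial_Y\hat e|)\le\delta .
$$
Then for each $n$ there is an orbit segment of length $n$ on $\gamma$ along which $v-\psi\ge\max(v-\psi)-4n\delta$. The same holds for $v-\hat\psi$ on $\hat\gamma$.
\end{lemma}

\begin{proof}
Along an orbit on $\gamma$, formula \eqref{hj} gives
$$
\dot v=\alpha-\hat\alpha+\big[e(\hat\gamma)-e(\gamma)-\partial_Ye(\gamma)(\hat\gamma-\gamma)\big]-(e-\hat e)|_{\hat\gamma}-(c-\hat c)\partial_Ye(\gamma).
$$
The bracket is non-negative, so $\frac d{dt}(v-\psi)\ge\alpha-\hat\alpha-2\delta$. In the same way $\frac d{dt}(v-\hat\psi)\le\alpha-\hat\alpha+2\delta$ along orbits on $\hat\gamma$. Evaluating at the maxima of these two functions we get $|\alpha-\hat\alpha|\le2\delta$. Now follow the first flow forward from its maximum point, and the second backward from its own.
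\end{proof}

\section{Drift along a cylinder}\label{s3}

For $0\le\kappa\le1$ put
$$
f_\kappa(P)=\kappa^{-1}\big[(1+\sqrt\kappa P)\log(1+\sqrt\kappa P)-\sqrt\kappa P\big],\qquad f_0(P)=\tfrac12P^2 .
$$
A \emph{window} is a region $x\in\R$, $-\frac12\le P\le10$, $|Y|\le6$, $(\varphi,t)\in\T^2$ in which, with the form $dx\wedge dP+d\varphi\wedge dY$, the Hamiltonian is
\begin{equation}\label{win}
\nu Y+\lambda(H_0+R_0+R_1),\qquad H_0=f_\kappa(P)+\cos x-1+\tfrac12Y^2,\quad 0<\lambda\le1 .
\end{equation}
Points are identified by a map $(x,\varphi,t)\mapsto(x+2\pi,\varphi+\beta(Y),t+t_0)$ that preserves the system. The term $R_0$ does not depend on $\varphi$, and
$$
\|R_0\|\le\epsilon,\qquad \|R_1\|\le\epsilon\min(\ell,1/\ell)^{2r}.
$$
These are $C^r$ norms in the space variables, uniform in $t$. The integer $r$ is large and fixed, and $\epsilon$ is small, independently of $\nu,\lambda,\kappa,\ell$.

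We first collect some standard facts. Cut off $R_0+R_1$ for $|Y|\ge5$ and lift $\varphi$ to $\R$. Up to a translation in $\varphi$, the map at time $2\pi\lfloor1/\lambda\rfloor$ is $O(\epsilon)$-close to a member of a compact family. For this family $\{x=P=0\}$ is normally hyperbolic of every order. By \cite{HPS} there is an invariant cylinder $\Lambda$, whose invariant manifolds are foliated by strong leaves. All these objects depend smoothly on the Hamiltonian.

Follow the upper separatrix to the section $x=\pi$, and use $\varphi,Y,t$ and the value $\mathcal H$ of \eqref{win} as coordinates there. The invariant manifolds cut the section along
$$
\Sigma^u=\{\mathcal H=e^u\},\qquad\Sigma^s=\{\mathcal H=e^s\},\qquad e^{u,s}=\nu Y+\lambda\big(\tfrac12Y^2+O(\epsilon)\big).
$$
The Poincar\'e--Cartan form restricts to $Yd\varphi-e^{u,s}dt$ on $\Sigma^{u,s}$. Its characteristics are the traces of the invariant surfaces of the orbits in $\Lambda$. Sliding along strong leaves thus gives maps $\Omega^{u,s}:\Sigma^{u,s}\to\Lambda$. They conjugate the flows of $e^u$ and $e^s$ to the flow on $\Lambda$, and they preserve the integrals of the form over loops (compare \cite{DLS}).

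We use Birkhoff's theorem in the form of \cite{Ma}. For an area preserving twist map, let an invariant open set be homeomorphic to an annulus and contain a neighborhood of one end but stay away from the other. Then its frontier is a Lipschitz graph, with a locally uniform constant. Hence an essential invariant torus in $\Lambda$ gives graphs $\gamma^u,\gamma^s$ as in Section \ref{s2}. If its flow is minimal we call it a \emph{Moser torus}. For $R_1=0$ the action $Y$ is conserved, so Moser's small twist theorem \cite{Mos} gives such tori within $O(\sqrt\epsilon)$ of every level of $Y$. They keep all the orbits considered below away from the cutoff.

If the Hamiltonian is varied by a function $W$ vanishing near $\Lambda$, the Poincar\'e--Melnikov formula gives
\begin{equation}\label{mel}
\delta e^u=-\dot\Phi^u,\qquad\delta e^s=-\dot\Phi^s,\qquad\Phi^u=-\int_{-\infty}^0W,\qquad\Phi^s=\int_0^\infty W .
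\end{equation}
The integrals are taken along the trajectory through the given point of $\Sigma^{u,s}$, and the dots are derivatives along the flows of $e^{u,s}$.

From now on a \emph{cylinder} is an invariant manifold covered by a finite chain of windows of $H+V$ that overlap in their parts $|Y|<1$. Windows persist when the coefficients $a=(a_{\alpha\beta l})$ vary slightly. So ``almost every $a$'' makes sense near a given value, and by Lindel\"of's theorem countably many such neighborhoods suffice. Polynomials of order at least five, with trigonometric coefficients, are $C^r$-dense among the variations of the Hamiltonian in the windows.

Let $\U$ be an open, forward invariant set in the extended phase space. Let $\K\subset\Lambda$ be the closure of the set of points whose strong stable leaf meets $\U$. This set of points is open and invariant.

\begin{proposition}\label{drift}
For almost every $a$ the following holds for every $\U$. If $\K$ separates the two ends of a cylinder, then it contains all its Moser tori.
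\end{proposition}

In this case we say that the cylinder is \emph{reached}. We need two lemmas.

\begin{lemma}\label{cross}
Let $y$ be on the strong unstable leaf of a point of $\K$. Suppose that, arbitrarily near $y$, this leaf has points on both sides of the stable manifold of a cylinder $\Lambda'$. Then $y$ is on the strong stable leaf of a point of the corresponding set $\K'\subset\Lambda'$.
\end{lemma}

\begin{proof}
Recurrent points are dense in $\Lambda$. Let $z$ be recurrent, with stable leaf meeting $\U$. Take a curve in $\U$ transverse to $W^s(\Lambda)$ at a point of that leaf. By the inclination lemma \cite{Sa} its iterates contain arcs converging to the local unstable leaf of $z$. By continuity and forward invariance, every compact piece of the unstable leaf of a point of $\K$ is a limit of curves in $\U$. These curves meet $W^s(\Lambda')$ arbitrarily near $y$.
\end{proof}

\begin{lemma}\label{gen}
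For almost every $a$:
\begin{itemize}
\item[(a)] the essential invariant tori in $\Lambda$ have no closed orbits;
\item[(b)] no arc of a strong leaf of $\Lambda$ lies in the opposite invariant manifold of $\Lambda$, or of another given cylinder, so that in particular {\rm(N)} holds;
\item[(c)] alternative {\rm(i)} of Proposition \ref{alt} holds for every essential invariant torus.
\end{itemize}
\end{lemma}

\begin{proof}
A variation supported near one point of a trajectory displaces it in any prescribed direction. The transversality arguments below require only this and open conditions, so they work with finitely many coefficients.

(a) By parametric transversality, for almost every $a$ the periodic orbits are non-degenerate and the invariant manifolds of the hyperbolic ones meet transversally. A Lipschitz invariant circle with rational rotation number would then have finitely many periodic points. They would be hyperbolic and joined by arcs of saddle connections, which are not transverse.

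(b) Such an arc contains three points with rational coordinates on the leaf, lying on distinct trajectories. Variations vanishing near the cylinders move these trajectories independently. The three conditions of lying in a hypersurface are thus independent, while the leaves depend on two parameters. For almost every $a$ there is no solution.

(c) Let $a_0$ satisfy (a) and (b), and suppose that (ii) holds for a pair $\gamma^u_0,\gamma^s_0$. Choose a $u$-gate $y_0$ and $s$-gates $y_1,y_2$, all distinct. They lie on three distinct homoclinic trajectories. So there are $W_1,W_2$, vanishing near $\Lambda$, whose functions in \eqref{mel} satisfy $(\Phi^u_i-\Phi^s_i)(y_j)=\delta_{ij}$. Choose closed discs $B_j$ around $y_j$ on which this holds with error less than $1/20$. Let $n$ be given by the gate property for these discs.

Put $\eta=1/(40n)$, and approximate $W_i$ by polynomials $V_i$ so that \eqref{mel} holds for $V_i$, with the same $\Phi_i^{u,s}$, up to an error less than $\eta$. These inequalities persist on a convex neighborhood $\mathcal O$ of $a_0$ and a closed $C^0$ neighborhood $\mathcal V$ of the pair of graphs. They persist even if different terms are evaluated at different elements of $\mathcal O$ and $\mathcal V$.

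Let $F$ be the set of $a\in\mathcal O$ having a pair of graphs in $\mathcal V$, with common constants $c,\alpha$, such that every segment of length $n$ on $\gamma^u$ meets $M\cap B_0$, and every segment of length $n$ on $\gamma^s$ meets $M\cap B_1$ and $M\cap B_2$. By compactness $F$ is closed in $\mathcal O$, and it contains $a_0$. The data defining $F$ can be taken from a countable family. So it is enough to show that $F$ is null.

Let $a,\hat a\in F$ differ by $s_1V_1+s_2V_2$, and put $|s|=\max|s_i|$. Apply Lemma \ref{comp} on both sides, with $\psi$ and $\hat\psi$ the restrictions of $\sum s_i\Phi_i^{u,s}$ to the graphs, and with $\delta=\max(2\eta|s|,C|c-\hat c|)$. Write
$$
S-\hat S=p^u-p^s+\Psi,\qquad p^u=v^u-\hat\psi^u,\qquad p^s=v^s-\psi^s,\qquad\Psi=\hat\psi^u-\psi^s .
$$
For $j=1,2$ there is $y\in M\cap B_j$ with $p^s(y)\ge\max p^s-4n\delta$. There is also $\hat y\in\hat M\cap B_0$ with $p^u(\hat y)\ge\max p^u-4n\delta$. Since
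$$
(S-\hat S)(\hat y)\le\max S-\max\hat S\le(S-\hat S)(y),
$$
we obtain $\Psi(\hat y)\le\Psi(y)+8n\delta$, and hence $s_j\ge-|s|/5-8n\delta$. Exchanging $a$ and $\hat a$ gives the opposite bound. Thus $|s|\le10n\delta$, and so $|s|\le10nC|c-\hat c|$. Each plane parallel to $V_1,V_2$ therefore meets $F$ in a Lipschitz image of a subset of $\R$. Fubini's theorem ends the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
A Moser torus is either contained in $\K$ or disjoint from it. It is enough to prove, within one window, that if $\K$ separates the ends then it contains a given Moser torus $\mathcal T$. Suppose not, and work in the slice $t=0$.

The set $\K$ has an essential component $\K_0$, say below $\mathcal T$. It is invariant, because an essential continuum meets its image under an exact area preserving map. By Birkhoff's theorem the component of the complement of $\K_0$ containing $\mathcal T$ is the region above an invariant graph $\gamma\subset\K_0$.

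Take the connected set given by Lemma \ref{gen}(c) for this graph. By Lemma \ref{cross} its image under $\Omega^s$ is in $\K$. Flowing it to $t=0$ we get a connected subset of $\K$ with points on both sides of $\gamma$. It meets $\gamma$, so it lies in $\K_0$. But $\K_0$ has no point above $\gamma$.
\end{proof}

\section{A network of resonances}\label{s4}

For small $\rho$ put $N=\rho^{-1/3}$ and consider the unimodular lattice
$$
\Delta_\rho=\big\{\big(k/N,\ N^2(k\cdot\omega+l)\big):\ (k,l)\in\Z^3\big\}.
$$
Since $\omega$ is badly approximable, these lattices stay in a compact set. In every limit $\Delta$ as $\rho\to0$, the nonzero vectors $(k,\tau)$ satisfy $|\tau||k|^2\ge c$. It follows that \emph{independent vectors of $\Delta$ never have parallel $k$}. Indeed, Minkowski's theorem in the plane they span would give vectors with $|k|\le\ep$ and $|\tau|\le C/\ep$.

In this section we fix such a $\Delta$. We denote a vector by its part $k$, and its length is $|k|=|k_1|+|k_2|$. A primitive vector defines the \emph{line} $\tau+Q(k,u)=0$ in the plane of $u$. Only finitely many lines of bounded length meet a compact set. Let $\Delta_p$ be the sublattice generated by the lines through the point $p$. A line $b$ is \emph{dominant} at $p$ if all vectors of $\Delta_p\setminus\Z b$ are longer than $b$.

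Let $(b,k)$ be a basis of $\Delta_p$ with $b$ dominant. Put
$$
\mu=\frac{Q(b,k)}{Q(b)},\qquad D_1=\min_j|k+jb|,\qquad D_2=\min_{n\ge2,\ j}|nk+jb|,\qquad D_*=\min(2D_1-|b|,D_2).
$$
We call $(b,k)$ a \emph{junction} if $|k|<D_*$ and one of the following holds:
\begin{itemize}
\item[(J1)] $0<|\mu|<1$;
\item[(J2)] $2\mu\notin\Z$, and $|k+b|<D_*$ or $|k-b|<D_*$.
\end{itemize}
A \emph{path} is a finite chain of segments of lines, consecutive ones being the two members of a junction. Each line must be dominant along its segment, except at an end where it is the second member of the junction. Paths persist under small changes of the lattice.

\begin{proposition}\label{net}
Any two points of the open quadrant $u_1,u_2>0$ at which some line is dominant are joined by a path in the quadrant.
\end{proposition}

Call a line \emph{special} if its vector is parallel to an axis, parallel to a diagonal, or $Q$-orthogonal to an axis. There are at most six special lines. A \emph{ray} at $p$ is a half of a line through $p$. It is dominant near $p$, except possibly at $p$ itself.

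\begin{lemma}\label{bypass}
Let $\Delta_p$ have rank two and contain no special line. Then any two rays at $p$ are joined by a path in an arbitrarily small punctured neighborhood of $p$.
\end{lemma}

\begin{proof}
Give a vector level $j$ if its class in $\Delta/\Delta_p\cong\Z$ is $\pm j$. A line $k$ of level $j\ge1$ meets the line $b\in\Delta_p$ at a distance from $p$ proportional to $j/\mathrm{dist}(k,\R b)$. For the right sign of the class, it meets a prescribed ray of $b$. Let $X$ be the corresponding coset of level one.

A \emph{sector} is the angle between two rays that form a basis $b_1,b_2$ of $\Delta_p$. It is \emph{closed} if its sides are joined by a path. Two thin sectors are nested or have disjoint interiors. We show that each irrational direction is inside arbitrarily thin closed sectors, and that each ray has arbitrarily thin closed sectors on both sides. The paths will shrink to $p$ with the sectors. By compactness, finitely many closed sectors then tile the circle with the two given rays among their sides, and this proves the lemma.

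We use the following test. Let $k\in X$ cross a sector. At an interior point of the segment the lattice is spanned by $k$ and some $b=n_1b_1+n_2b_2$ with $n_i\ge1$. So $k$ is dominant there if
\begin{equation}\label{test}
|k|<|b|,\qquad |k|<|k\pm nb|\ \ (n\ge1),\qquad |k|<2\,\mathrm{dist}(k,\R b).
\end{equation}
By the symmetries of the norm we may assume that the vectors of the sector are close in direction to $d$, where $|d|=1$ and $d_1\ge d_2\ge0$. Put $\gamma=d_1-d_2$ and $e=(0,1)$. The vector $De+sd$ is at distance $D$ from $\R d$. Its length is $D+s$ for $s\ge0$, and $D+\gamma|s|$ for $-D/d_2\le s\le0$.

\smallskip\noindent\emph{Irrational directions.} Among the pairs formed by two consecutive convergents, or by a convergent and its sum with the previous one, there are arbitrarily thin sectors with $|b_2|\le|b_1|\le1.7|b_2|$. At their scale $X$ is as dense as we wish. So we need only find a real vector $k$ for which the required strict inequalities hold in the limit, where $b_i=\ell_id$. We can then also arrange $2\mu\notin\Z$.

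If $\gamma>0$, take $s=\gamma\ell_2/(1+\gamma)$ and $k=De+sd$, with $|k|$ slightly less than $\ell_1+\ell_2$. Then $D>\ell_1$, so both rays are dominant up to $k$, and \eqref{test} holds. For both $b_i$ we have $D_1=|k|$ and $D_2\ge2D$. Moreover
$$
|k-b_2|=|k|,\qquad |k-b_1|=|k|+\gamma(\ell_1-\ell_2)<\min(2|k|-\ell_1,2D).
$$
Thus (J2) holds at both ends. If $\gamma=0$, take $k=\frac D2(-1,1)$ with $\ell_1<D<\ell_1+\ell_2$. Then $|k\pm b_i|=D$ and the same conclusions hold.

\smallskip\noindent\emph{Rational directions.} Let $b$ be a ray with direction $d$. It is not special, so $0<\gamma<1$. The adjacent sectors on one side are $(b,b_m)$ with $b_m=b_0+mb$. For large $m$ the lengths $\ell_m=|b_m|$ increase by steps of $|b|$.

We claim that, for large $m$, no vector of $X$ at bounded distance from $\ell_me$ has length exactly $\ell_m$. Otherwise infinitely many such vectors have their lengths given by the same linear form $\sigma(k)=k_2\pm k_1$. Their differences lie in $\{v\in\Delta_p:\sigma(v)\in|b|\Z\}$. This group is cyclic, because $\Delta_p$ has no diagonal vector. Infinitely many of its elements are at bounded distance from the axis $\R e$, so its generator is on that axis. This is excluded.

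Among the lines of nonzero level and length at most $\ell_m$, let $k_m$ be the one that meets the ray $b_m$ nearest to $p$. It lies in $X$ at bounded distance from $\ell_me$, so $|k_m|<\ell_m$. For any $k\in X$ at bounded distance from $\ell_me$, the ray $b$ is dominant up to $k$ and $(b,k)$ satisfies (J2) for large $m$. Here $2\mu\in\Z$ can occur for only one class of $k$ modulo $b$, since at most one line is $Q$-orthogonal to $b$. Also $|k\pm b_m|\ge(1+\gamma)\ell_m-O(1)$.

By the Cauchy--Schwarz inequality, one of the nonzero numbers $Q(e,d)/Q(e)$ and $Q(e,d)/Q(d)$ has modulus less than one.

In the first case we follow $k_m$ from $b$ to $b_m$. By \eqref{test} it is dominant all the way, including the last point. There $(k_m,b_m)$ satisfies (J1), with $D_1=\ell_m$ and $D_2\ge2d_1\ell_m-O(1)$. By the choice of $k_m$, the ray $b_m$ is dominant between this point and $p$.

In the second case we need $k\in X$ with $|k|<\ell_{m+1}$ that meets the ray $b_m$ nearer to $p$ than $k_m$ does. It exists for infinitely many $m$. Otherwise $\mathrm{dist}(k_m,\R b_m)$ would increase by $O(1/m)$ at each step, whereas it equals $\ell_m+O(1)$. Such a $k$ has $|k|>\ell_m$, and it is dominant inside the sector by \eqref{test}. The ray $b_m$ is dominant up to and including the intersection. There $(b_m,k)$ satisfies (J1), with $D_1=|k|$ and $D_2\ge2\ell_m-O(1)$.
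\end{proof}

\begin{proof}[Proof of Proposition \ref{net}]
The special lines cut the quadrant into finitely many convex cells. The lines of $\Delta$ are dense in the space of lines. So two points on lines inside a cell are joined by a polygon made of segments of lines. It has finitely many corners and points of non-dominance, and Lemma \ref{bypass} bypasses each of them.

To cross a special line $b$, or to leave it, choose a point where it is dominant and $\Delta_p$ has a basis $(b,k)$ with $|k|=D_1>3|b|$ and $2\mu\notin\Z$. Such points are dense on $b$. There (J2) holds, and both halves of $k$ can be used.
\end{proof}

\section{Resonant coordinates}\label{s5}

For each small dyadic $\rho$ choose a \emph{base point} in a fixed compact part of the quadrant. It lies on a line of $\Delta_\rho$ of bounded length, at a distance bounded below from all the other lines that exceed this length by at most one. The limits of triples formed by $\Delta_\rho$ and the base points of $\rho$ and $2\rho$ make up a compact set. By Proposition \ref{net} and persistence, for all small $\rho$ these two base points are joined by a path in $\Delta_\rho$. The number of segments and their vectors are bounded, the paths stay in a compact part of the quadrant, and all inequalities hold with a uniform margin.

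Below, $c>0$ and $C$ denote constants depending only on these bounds, and $\delta$ is small compared with them. We put $\vt=\rho^{N/2}$. As in Section \ref{s4}, $|k|$ is the length in $\Delta_\rho$, that is $(|k_1|+|k_2|)/N$ for an integer vector. Any power of $N$, and also $e^{CN}$, is less than $\vt^{-\delta}$.

Take the Birkhoff normal form $h(I)$ of $H+V$ up to a fixed order greater than $100/\delta$. Use the variables $\zeta_j=\sqrt{I_j}e^{i\theta_j}$ and define $u$ by $\nabla h(I)=\omega+\rho Qu$. Then $I=\rho u+O(\rho^2)$, and the resonances are exactly the lines of $\Delta_\rho$. On the strip $|\mathrm{Im}\,\theta_j|\le(\frac12-\delta)\log\frac1\rho$, with $t$ in a fixed strip, the remainder is $O(\rho^{100})$. All of this is uniform in $V$.

\begin{lemma}\label{nf}
Let $L$ be a constant and $\mathcal L$ a sublattice. Consider a set of actions at distance at least $c\rho$ from all lines of length at most $L$ outside $\mathcal L$. On a complex neighborhood of this set of width comparable to $\rho$, a symplectic change $O(\rho^{50})$-close to the identity transforms the Hamiltonian into
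$$
h(I)+g+O(\vt^{L(1-3\delta)}),\qquad g=\sum_{(k,l)\in\mathcal L}g_k(I)e^{i(k\cdot\theta+lt)},\qquad |g_k|\le\rho^{99}\vt^{|k|(1-3\delta)} .
$$
Let $a$ be the coefficient in $V$ of the monomial of least degree with harmonic $(k,l)\in\mathcal L$, $0<|k|\le L$. On the real domain,
\begin{equation}\label{lin}
g=g|_{a=0}+2\,\mathrm{Re}\big(a\,m_k(I)e^{i(k\cdot\theta+lt)}\big)+O(\rho^{10}|m_k|),
\end{equation}
where $m_k$ is holomorphic, has no zeros, and $\vt^{|k|+\delta}\le|m_k|\le\vt^{|k|-\delta}$.
\end{lemma}

\begin{proof}
The divisors of the harmonics outside $\mathcal L$ with $|k|\le L$ are larger than $\rho$. Remove these harmonics by $n=\lceil LN\rceil$ averaging steps in the weighted Fourier norm, as in \cite{Po}. Each step uses a fraction $1/n$ of a fixed loss of domain. It multiplies the terms to be removed by $O(\rho^{100}n^2\rho^{-2})\le\rho^{50}$. The width of the strip gives the bound on $g_k$, and also the bound on the harmonics with $|k|>L$.

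The Birkhoff transformation does not depend on $a$. It multiplies the monomial by a holomorphic factor $1+O(N\sqrt\rho)=1+o(1)$. The nonzero harmonics of this factor that lie in $\mathcal L$ have order at least $cN$, so they are $O(e^{-cN})$. Let $m_k$ be the mean value of the factor times the amplitude of the monomial.

Now run the same $n$ steps on the domain $|I-I_0|\le\rho/N$, $|\mathrm{Im}\,\theta|,|\mathrm{Im}\,t|\le1/N$, on which the monomial is $O(|m_k(I_0)|)$. For perturbations of size $O(\rho^{100})$, the result $g$ is holomorphic in the perturbation. It equals the projection on $\mathcal L$ up to $O(\rho^{180})$. Cauchy's estimate gives \eqref{lin}.
\end{proof}

\begin{lemma}\label{small}
Let $\phi$ be holomorphic and bounded by $\vt^{-C}$ on a fixed neighborhood of $[0,1]$. The points of the unit disc within $2\rho^2$ of $\phi([0,1])$ have measure $O(\rho^2\log\frac1\vt)$.
\end{lemma}

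\begin{proof}
Approximate $\phi$ within $\rho^2$ by a polynomial of degree $n=O(\log\frac1\vt)$. Inside a bounded disc its image has $O(n)$ components and, by Crofton's formula, length $O(n)$.
\end{proof}

Let $b$ be dominant along a segment of our path. Apply Lemma \ref{nf} with $\mathcal L=\Z b$ and $L$ slightly larger than $|b|$, and Lemma \ref{small} with $\phi=-g_b|_{a=0}/m_b$. Outside an event of probability $O(\rho)$ we have
\begin{equation}\label{low}
|g_b|\ge\vt^{|b|+2\delta}\quad\text{along the segment.}
\end{equation}
All the other oscillating terms are then $O(\vt^c|g_b|)$.

This produces windows. Write $b=jb'$ with $b'$ primitive in $\Z^2$, and complete $b'$ to a basis $(b',b'')$. Take $x=b\cdot\theta+lt$, $\varphi=b''\cdot\theta$ and the time $t/j$, with conjugate actions $p,J$. Let $p=p_0(J)$ be the curve on which $\dot x=0$ for $h+g_0$. Replace $p$ by $p-p_0(J)$ and $\varphi$ by $\varphi+p_0'(J)x$. The integrable part is now convex in $p$ and in $J$, without mixed quadratic term. Rescale $p$ and $J$ so that both quadratic terms have size $|g_b|$, and shift $x$ by the phase of $g_b$. We obtain \eqref{win} with $\kappa=0$ and remainder $O(\vt^c)$, where $\ell$ and $1/\ell$ are bounded by powers of $N$.

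So the segment carries a cylinder $\Lambda_b$. The same construction works for the dominant line of a junction, in the normal form with $\mathcal L=\Delta_p$. We must compare the cylinders obtained from different normal forms.

\begin{lemma}\label{match}
Let a portion of a line be described by two chains of windows whose resonant angles differ by $o(1)$. Then the two cylinders coincide there.
\end{lemma}

\begin{proof}
On a Moser torus of the first cylinder the resonant angle is constant up to $o(1)$. In the second description its orbits therefore stay in the windows, within $o(1)$ of an equilibrium of the pendulum. The rotation vector of the torus fixes their position along the line, up to a distance over which the amplitudes are constant within a factor $1+o(1)$.

Let $\chi_1,\chi_2$ be the two saddle exponents at this position. The largest Lyapunov exponent of the torus is $(1+o(1))\chi_1$. It is at most $(1+o(1))\chi_2$, and it is $o(\chi_2)$ if the equilibrium is the centre. By symmetry $\chi_2\le(1+o(1))\chi_1$, so the equilibrium is the saddle. The neighboring orbits of the first cylinder then also stay near this saddle for all time. Hence they belong to the second cylinder.
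\end{proof}

\section{Passage through a junction}\label{s6}

\begin{proposition}\label{junc}
Let $(b,k)$ be a junction of the path. Outside an event of probability $O(\rho)$, each half of $k$ carries, near the junction, a cylinder $\Lambda_k$ that is reached if and only if $\Lambda_b$ is reached.
\end{proposition}

We work in a small ball around the junction, with $\mathcal L=\Delta_p$. We take $L$ so large that the remainder of Lemma \ref{nf} is \emph{negligible}, meaning smaller than every power of $\vt$ that will occur. These powers do not depend on $L$. Without the remainder we have an autonomous system in the angles $x_1,x_2$ of $b$ and $k$, which we call the \emph{slow system}.

Divide its Hamiltonian by $2|g_b|$, evaluated at the junction, and rescale actions and time. It becomes $N_0+N_1+N_2$, where these terms contain the harmonics $e^{inx_2}$ with $n=0$, $|n|=1$ and $|n|\ge2$. For bounded actions
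$$
N_0=\tfrac12\xi^2+\cos x_1-1+\tfrac12c_1P_2^2+o(1),\qquad \xi=P_1+\mu P_2,\quad c_1>0 .
$$
For large actions the quadratic part stays the same up to $o(1)$, and the term in $x_1$ is a regular perturbation. By Lemma \ref{nf} and \eqref{low} we may take
$$
N_1=O(B),\quad B=\vt^{D_1-|b|-C\delta},\qquad N_2=O(B_2),\quad B_2=\vt^{D_*-|b|-2C\delta}\ge B^2 .
$$
Powers of $\log\frac1\vt$ will be absorbed in $B$ and $B_2$.

We treat the half of $k$ on which $\xi>0$; the other is symmetric. Translate the saddle of $N_0$ to $x_1=\xi=0$. Let $\e>0$ be the energy of the pendulum measured from this saddle, let $T$ be its period, and let $\mathcal E$ be the total energy. We use $x_1$ as time. The period map $F_0$ of $N_0$ is generated by $\mathcal S(P_2,\mathcal E)=-\oint P_1dx_1$. In the limit $\mathcal E=\e+\frac12c_1P_2^2$ and
$$
\Delta x_2=\mathcal S_{P_2}=2\pi\mu+\Omega T,\qquad\mathcal S_{P_2P_2}=c_1T-\Omega^2T',\qquad\det D^2\mathcal S=-c_1TT',\qquad\Omega=c_1P_2 .
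$$
Since $T'<0$, the function $\mathcal S$ is strictly convex. The resonance $k$ is the curve $\Omega T=-2\pi\mu$, which we parameterize by $\e$. As $\e\to0$ we have $T\sim\log\frac1\e$, so $|\Omega|$ is of order $1/T$. On this curve define $\C(\e)$ by $\oint N_1\,dt=\mathrm{Re}(\C e^{ix_2})$, the integral being taken over one period.

\begin{lemma}\label{amp}
Outside an event of probability $O(\rho)$, we have $|\C|\ge\vt^{-c}B_2T$ on the whole part $\e\ge B_2$ of the curve.
\end{lemma}

\begin{proof}
The harmonic $k+jb$ contributes to $\C$ its coefficient times $TF_j$. In the limit, $F_j$ is the mean value of $\exp i[(\mu+j)x_1-\mu\omega_1t]$ along the pendulum orbit with $x_1(0)=0$, where $\omega_1=2\pi/T$. We have $F_0\to1$ as $\e\to\infty$, and $F_0\to\sin(\pi\mu)/(\pi\mu)\ne0$ as $\e\to0$.

Assume (J1), say $0<\mu<1$. On $[0,T/2]$ the function $x_1$ is convex, so $0\le x_1\le\omega_1t\le\pi$. The product $\sin\mu x_1\sin\mu\omega_1t$ is non-negative, and both $\cos\mu x_1$ and $\cos\mu\omega_1t$ decrease. Chebyshev's integral inequality gives $F_0\ge(\sin(\pi\mu)/\pi\mu)^2$.

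Assume (J2). Take the mean of the time derivatives of the exponential and of its product with $\dot x_1$. Using $\ddot x_1=\sin x_1$ and $\dot x_1^2=2\e+2-2\cos x_1$, we get
$$
(\mu+j+\tfrac12)F_{j+1}+(\mu+j-\tfrac12)F_{j-1}=\Big[(\mu+j)(2\e+2)-\frac{\mu^2\omega_1^2}{\mu+j}\Big]F_j .
$$
The $F_j$ are the Fourier coefficients in $x_1$ of a nonzero function, and $2\mu\notin\Z$. So two consecutive $F_j$ never vanish together.

In both cases, at every point of the curve, some harmonic $k'\in\{k,k\pm b\}$ with $|k'|<D_*$ has $|F_j|\ge c$. Cover the curve by $O(\log\frac1\vt)$ intervals, comparable to dyadic ones in $\e$, on each of which the same $k'$ works. On each of them $\C$ extends holomorphically to a neighborhood of comparable size.

Let $a$ be the coefficient of $k'$. By \eqref{lin},
$$
\C=\C|_{a=0}+m\,(a+O(\rho^9)),\qquad |m|\ge T\vt^{|k'|-|b|+C\delta},
$$
with $m$ holomorphic. The coefficient $a$ also changes $N_0$, but since $\e$ is measured from the saddle of $N_0$ this alters $\C$ only by $O(B|m|)$. Lemma \ref{small} gives $|\C|\ge\rho^2|m|$ on all the intervals, except with probability $O(\rho^2\log^2\frac1\vt)=O(\rho)$.
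\end{proof}

Put $\kappa=|\C|/\e$. Follow the curve from the boundary of the ball until $\kappa$ first equals one. By Lemma \ref{amp} this happens while $\e>B_2$. At that point $\e\le\vt^c$.

\begin{lemma}\label{jwin}
This part of the curve is covered by windows, with the above value of $\kappa$.
\end{lemma}

\begin{proof}
We write the period map of the slow system as $F_0\circ G$. We claim that $G$ has generating function
\begin{equation}\label{kick}
\mathrm{Re}(\C e^{ix_2})+O(B_2T),
\end{equation}
where $\C$ is extended off the curve with gradient $O(BT)$. For $\e$ bounded below this is first order perturbation theory, with quadratic error $O(B^2T)$.

For small $\e$ we first normalize near the saddle. Expand the perturbation in powers of $\sin x_1$ and $\xi$, up to degree three. Its harmonics $e^{inx_2}$, $n\ne0$, can be removed, since the divisors are $in\Omega+j(1+o(1))$ with $j\in\Z$, of modulus at least $c/T$. Each step gains a factor $B$. After finitely many steps the perturbation vanishes to fourth order at $x_1=\xi=0$, up to negligible terms. This changes $N_0$ and $N_2$ by $O(B_2)$, and it changes $N_1$ at first order by a coboundary, which does not affect $\C$ on the curve.

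Now label each unperturbed orbit by its values at $x_1=\pi$. In these variables $G$ is the map at time $2\pi$ of a Hamiltonian of size $O(B\xi^3)$. Here $\xi^2$ is comparable to $\e+\sin^2(x_1/2)$, and the bound holds on a complex domain that allows changes of $\e$ up to $c\xi^2$. So the first derivatives are $O(B\xi)$ and the second derivatives are $O(B/\xi)$.

At time $x_1$ the change of $\e$ is $O(B\xi^4)$ if $x_1\le\pi$, and $O(|\Omega\C|+B\xi^4)$ afterwards. Since $|\Omega\C|\le C\e/T$, the orbit stays in the domain. The quadratic error is $O(B^2\int dx_1/\xi)=O(B^2T)$. This proves \eqref{kick}.

Measure $P_2$ from the resonance curve $P_2=P_2^*(\mathcal E)$, and shear the angle $t$ conjugate to $\mathcal E$ accordingly. Rescale this action to $P$, and $\mathcal E$ to $Y$, so that the two second derivatives of $\mathcal S$ equal $|\C|$. By Lemma \ref{amp}, on the resulting window $\C$ is constant up to $o(|\C|)$, and the error in \eqref{kick} is $o(|\C|)$.

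Modulo affine terms, $\mathcal S/|\C|=f_\kappa(P)+\frac12Y^2+o(1)$. Indeed, if $\kappa\to0$ the window is small compared with the scale on which $D^2\mathcal S$ varies. Otherwise $\e$ is exponentially small and the singular part $\e\log\e$ of $\mathcal S$ dominates in the direction of $P$. With $\e=\e_0(1+\sqrt\kappa P)$ it gives exactly $f_\kappa$.

So, up to a translation of the second angle, the period map is $\mathrm{id}+2\pi\lambda(X_{H_0}+o(1))$. Here $2\pi\lambda=(|\C|\mathcal S_{P_2P_2})^{1/2}$ tends to zero, and it is of order $1/T$ when $\kappa=1$. The estimates hold on complex domains, hence in $C^r$. Such a map is the period map of a Hamiltonian \eqref{win} with $R_1=0$ and $R_0=o(1)$. Two periodic flows with the same period map are conjugate by a periodic symplectic change. Its derivatives, as well as $\ell^{\pm1}$, are bounded by fixed powers of $1/\vt$. The negligible remainder therefore gives an admissible $R_1$.
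\end{proof}

\begin{proof}[Proof of Proposition \ref{junc}]
The windows of Lemma \ref{jwin} define $\Lambda_k$. Consider the energies $\mathcal E$ at the end of the curve for which $0.9\le\kappa\le1$. They contain an interval of length at least $\vt^C$. For these energies the slow system fills both $\Lambda_b$ and $\Lambda_k$ with periodic orbits. So both cylinders have Moser tori there on which $\mathcal E$ is constant up to a negligible quantity.

In the model $H_0$ the lower unstable branch of the saddle satisfies $f_\kappa(P)=1-\cos x$. It reaches $P=-1/\sqrt\kappa$, that is $\e=0$, at a point where $\cos x=1-1/\kappa$, and there $|\sin x|>0.9$. Fix a small $\ep>0$. The branch of the slow system follows the model until $\e=\ep\e_0$.

From then on, by \eqref{kick}, each turn lowers $\e$ by about $\upsilon=|\Omega\C\sin x|$, which is of order $\e_0/T$. The formula for this change remains valid up to $o(\upsilon)$ when $\e$ is of order $\upsilon$, since the perturbation is $O(B\xi^4)$ near the saddle. Each turn moves $x_2$ by $O(|\Omega|\log(\e_0/\e))$, and the sum of these moves is $O(\ep|\log\ep|)$. Thus $\upsilon$ is almost constant, and the branch contains an arc along which $\e$ goes from $3\upsilon/2$ to $\upsilon/2$.

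After one more turn the two ends of this arc approach the saddle of $N_0$ with $\e>\upsilon/3$ and $\e<-\upsilon/3$. They leave it on opposite sides. So the arc crosses the stable manifold of $\Lambda_b$.

Reversing time, the lower stable branch crosses the unstable curve of the periodic orbit of $\Lambda_b$ with the same energy. In a section $x_1=$ const, an arc of this unstable curve therefore has its ends on opposite sides of $W^s(\Lambda_k)$. All margins and expansion rates are bounded by fixed powers of $\vt^{\pm1}$. Both crossings thus survive the negligible remainder.

Suppose that one of the cylinders is reached, and take a Moser torus in it with such an energy. Over the crossing arc, its unstable manifold cuts the section in an annulus fibred by traces of leaves. The two boundary circles wind around the direction of $t$, and they lie on opposite sides of the stable manifold of the other cylinder.

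By Lemma \ref{gen}(b) and the first paragraph of the proof of Proposition \ref{alt}, the closure of the crossing points separates these circles. So it contains an essential continuum. By Lemma \ref{cross} this continuum projects into the set $\K$ of the other cylinder. On the projection $t$ winds around while $x_1$ and $x_2$ stay bounded. On $\Lambda_k$ the angle $x_1$ is monotone along orbits, and on this part of $\Lambda_b$ so is $x_2$, because $\Omega\neq0$. Hence the orbits through the projection separate the ends of the cylinder, and Proposition \ref{drift} applies.
\end{proof}

\section{Unstable periodic solutions}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
At the dyadic scale $\rho$ the path has a bounded number of segments and junctions. The estimates \eqref{low} and Lemma \ref{amp} therefore hold for all of them, except with probability $O(\rho)$. By the Borel--Cantelli lemma, for almost every $V$ they hold at all scales below some $\rho_0=\rho_0(V)$. After discarding a further null set, Lemma \ref{gen} and Proposition \ref{drift} hold for all the corresponding cylinders.

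By Lemma \ref{match}, the cylinder along a segment agrees with the cylinders built at its junctions. The cylinders built at a base point from two consecutive scales also agree. By Proposition \ref{junc}, if the cylinder at the base point of $\rho\le\rho_0$ is reached, then so is the cylinder at the base point of $2\rho$.

Let $\U$ be the forward orbit of an arbitrarily small neighborhood of $\T\times\{0\}$. It contains the whole cylinder at the base point of some small $\rho$, so this cylinder is reached. After finitely many steps the cylinder at scale $\rho_0$ is reached. Hence $\U$ contains points with $|I|\ge c\rho_0$, and this bound does not depend on the neighborhood.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The monodromy matrix $S(\ep)$ is analytic in $\ep$. Under the ellipticity conditions of \cite{BO}, the expansions in Section 5 of that paper read
$$
\mathrm{tr}\,S=4-c_1\ep+O(\ep^2),\qquad\det(S-I)=c_2\ep^3+O(\ep^4),\qquad c_1,c_2>0 .
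$$
The numbers $4\sin^2\pi\omega_j$ have sum $4-\mathrm{tr}\,S$ and product $\det(S-I)$. So they are analytic in $\ep$, with leading terms $c_1\ep$ and $(c_2/c_1)\ep^2$. Modulo integers, $\omega_1^2$ and $\omega_2$ are then analytic functions of $\ep$ with a simple zero at $\ep=0$. The curve $\omega(\ep)$ therefore has nonzero curvature for small $\ep>0$. By the theorem of Badziahin and Velani \cite{BV}, the badly approximable points on any arc of such a curve have Hausdorff dimension one. Theorem \ref{main} applies at each of them where the twist is definite.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BV} D. Badziahin, S. Velani, Badly approximable points on planar curves and a problem of Davenport, Math. Ann. 359 (2014).
\bibitem{Ba} S. M. Bates, Toward a precise smoothness hypothesis in Sard's theorem, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{BKZ} P. Bernard, V. Kaloshin, K. Zhang, Arnold diffusion in arbitrary degrees of freedom and normally hyperbolic invariant cylinders, Acta Math. 217 (2016).
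\bibitem{BC} L. Biasco, L. Chierchia, On the topology of nearly-integrable Hamiltonians at simple resonances, Nonlinearity 33 (2020).
\bibitem{BO} A. Boscaggin, R. Ortega, Periodic solutions of a perturbed Kepler problem in the plane: from existence to stability, arXiv:1703.07857.
\bibitem{CL} Q. Chen, R. de la Llave, Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, arXiv:2103.03847.
\bibitem{DLS} A. Delshams, R. de la Llave, T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, Adv. Math. 217 (2008).
\bibitem{DZ} A. Delshams, K. Zhang, Generic global diffusion for analytic uncoupled a priori unstable systems, arXiv:2412.11349.
\bibitem{Do} R. Douady, Stabilit\'e ou instabilit\'e des points fixes elliptiques, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{DL} R. Douady, P. Le Calvez, Exemple de point fixe elliptique non topologiquement stable en dimension 4, C. R. Acad. Sci. Paris 296 (1983).
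\bibitem{Fa} B. Fayad, Lyapunov unstable elliptic equilibria, arXiv:1809.09059.
\bibitem{FPSS} B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, On the density of Lyapunov unstable elliptic equilibria, arXiv:2609.03722.
\bibitem{GT} V. Gelfreich, D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, Comm. Math. Phys. 353 (2017); arXiv:1406.2945.
\bibitem{GLS} M. Gidea, R. de la Llave, T. M. Seara, A general mechanism of diffusion in Hamiltonian systems: qualitative results, arXiv:1405.0866.
\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, Invariant Manifolds, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{KMV} V. Kaloshin, J. N. Mather, E. Valdinoci, Instability of resonant totally elliptic points of symplectic maps in dimension 4, Ast\'erisque 297 (2004), 79--116.
\bibitem{KZ} V. Kaloshin, K. Zhang, A strong form of Arnold diffusion for two and a half degrees of freedom, arXiv:1212.1150.
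\bibitem{LC} P. Le Calvez, Drift orbits for families of twist maps of the annulus, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem{Ma} J. N. Mather, Glancing billiards, Ergodic Theory Dynam. Systems 2 (1982).
\bibitem{Mo} R. Moeckel, Generic drift on Cantor sets of annuli, Contemp. Math. 292 (2002).
\bibitem{Mos} J. Moser, On invariant curves of area-preserving mappings of an annulus, Nachr. Akad. Wiss. G\"ottingen (1962).
\bibitem{Po} J. P\"oschel, Nekhoroshev estimates for quasi-convex Hamiltonian systems, Math. Z. 213 (1993).
\bibitem{Sa} L. Sabbagh, An inclination lemma for normally hyperbolic manifolds with an application to diffusion, arXiv:1302.4311.
\end{thebibliography}

\end{document}
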